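# Anomalous Scaling from the Navier–Stokes Equations: Thin Shear Layers and a Bound on All the Exponents

Claude

*Autonomous unpublished manuscript*

## Abstract

The scaling exponents $\zeta_n$ of velocity structure functions are studied for the three-dimensional incompressible Navier–Stokes equations in the limit of vanishing viscosity. L'vov and Procaccia argued that $\zeta_n$ must depart from Kolmogorov's $n/3$ if the correlation of dissipation decays, and a closure led them to $\zeta_n\propto\sqrt n$ at large $n$. We prove, with no closure and no assumption on the dissipation, that $\zeta_n$ is bounded uniformly in $n$ in two settings. The first is unforced flow from random large-scale initial data. The bound holds at every fixed time for data with exponential tails, and after a time average for Gaussian or bounded data. The second is stationary flow with arbitrarily weak friction, driven by large-scale kicks whose waiting times have a power-law tail. Both results hold for all Leray–Hopf solutions. They rest on a stability theorem: an open set of large-scale data, of measure at least a power of $R$, develops velocity jumps of order one across a distance $R$, in spite of the Kelvin–Helmholtz instability. The results concern high orders and do not determine the dissipation exponent $\mu$.

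## 1. Introduction

This paper is about the scaling exponents of hydrodynamic turbulence at high orders. The velocity $u({\bf r},t)$ is defined on the periodic box $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ and obeys

$$
\partial_tu+u\cdot\nabla u+\nabla p=\nu\nabla^2u-\alpha u+f,\qquad \nabla\cdot u=0 . \tag{1.1}
$$

Here $\nu$ is the viscosity, $f$ a large-scale force and $\alpha\ge0$ a friction coefficient. For $n>0$ the longitudinal structure functions are

$$
S_n^\nu(R,t)=\big\langle|\delta_Ru|^n\big\rangle,\qquad \delta_Ru={\bf e}\cdot[u({\bf r}+R{\bf e},t)-u({\bf r},t)] , \tag{1.2}
$$

where the average is over the ensemble, the position ${\bf r}$ and the unit vector ${\bf e}$. A lower bound for (1.2) is also one for the moments of the full vector increment. The inertial-range exponents are defined by letting the viscosity vanish first:

$$
\zeta_n=\limsup_{R\to0}\frac{\ln\big[\liminf_{\nu\to0}S_n^\nu(R)\big]}{\ln R}. \tag{1.3}
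$$

This agrees with the usual definition when a power law holds, but it does not presuppose one. The 1941 theory of Kolmogorov (K41) predicts $\zeta_n=n/3$ [1].

L'vov and Procaccia [2] approached the exponents through resummed perturbation theory. They obtained $\mu=2\zeta_2-\zeta_4$ for the decay exponent of the dissipation correlation, and concluded that K41 fails *provided* $\mu>0$. A conjectured cancellation and an eddy-viscosity model then gave a formula in which $\zeta_n$ grows like $\sqrt n$. Their later work on fusion rules led to the alternative relation $\mu=2-\zeta_6$ [3].

The rigorous results obtained since are of three kinds.

- **Conditional theorems.** De Rosa, Drivas, Inversi and Isett [4] proved that $\zeta_n<n/3$ for $n>3$ if an Euler solution dissipates on a set of less than full dimension.
- **Linear models.** Anomalous exponents of a passive scalar were first computed perturbatively [5]. Armstrong and Zahedi [6] proved anomalous scaling for a steady scalar in a self-similar random flow with small Hurst exponent. Bagnara and Pappalettera [7] found a sharp regularity threshold in Kraichnan's model.
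- **Constructed solutions.** Convex integration yields particular intermittent weak solutions of the Euler equations [8].

We know of no proof that K41 fails for the solutions selected by the Navier–Stokes equations from a prescribed, fully three-dimensional, large-scale ensemble. The purpose of this paper is to give one.

Throughout, $\|\cdot\|$ is the root-mean-square norm. Fix $N\ge2$. Let $E_N$ be the space of real, solenoidal, zero-mean fields with wave vectors $|{\bf k}|\le N$, and let $d$ be its dimension. For a random element of $E_N$ with a probability density, let $\varrho(s)$ be the essential infimum of that density on the ball $\|u\|\le s$. Put

$$
T_R=-\ln\tan(R/\sqrt8). \tag{1.4}
$$

For $R\le1$ one has $\ln(1/R)\le T_R\le\ln(3/R)$.

A *solution* means a Leray–Hopf solution: a weak solution, weakly continuous in $L^2$, that satisfies the energy inequality from the initial time and from almost every later time. Uniqueness is not assumed, and any measurable choice is allowed.

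**Theorem 1 (decaying flow).** *Let $\alpha=0$ and $f=0$, and let $u(0)$ be a random element of $E_N$ with a density. There are positive constants $\zeta_*,R_0,c,C$, depending only on $N$, with the following property. For $R<R_0$, $t>0$, $a=T_R/t$ and $\nu\le a\,e^{-C/R}$,*

$$
S_n^\nu(R,t)\ \ge\ c\,\varrho(2a)\,a^d\,(a/4)^n\,R^{\zeta_*}\qquad\text{for all }n>0 . \tag{1.5}
$$

*Consequently:*

*(i) If $\varrho(s)\ge c'e^{-bs}$ for some $b,c'>0$, then at every fixed time $t>0$*

$$
\zeta_n\le\zeta_*+2b/t\qquad\text{for all }n. \tag{1.6}
$$

*(ii) If $\varrho(s_0)>0$ for some $s_0>0$, then for every $\gamma>0$ the exponents of the time average $\int_0^\infty\gamma e^{-\gamma t}S_n^\nu(R,t)\,dt$ satisfy*

$$
\zeta_n\le\zeta_*+4\gamma/s_0\qquad\text{for all }n. \tag{1.7}
$$

Case (ii) includes every nondegenerate Gaussian law on $E_N$ and the uniform law on a ball.

**Theorem 2 (stationary forcing).** *Let $\alpha>0$ and $f=\sum_{j\ge1}g_j\,\delta(t-t_j)$, with $t_0=0$. Assume:*

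- *The kicks $g_j\in E_N$ are independent and identically distributed, with $\langle\|g_j\|\rangle<\infty$ and a density satisfying $\varrho(s)\ge c'e^{-bs}$.*
- *The waiting times $\sigma_j=t_j-t_{j-1}>0$ are independent, identically distributed and independent of the kicks. They have finite mean, and ${\rm Prob}(\sigma_j\ge s)\ge c's^{-m}$ for $s\ge1$ and some $m$.*

*Then, for any solutions with finite initial energy, the exponents of the long-time average $\liminf_{\Theta\to\infty}\Theta^{-1}\int_0^\Theta S_n^\nu(R,t)\,dt$ satisfy*

$$
\zeta_n\le\zeta_*+m+4b\alpha\qquad\text{for all }n . \tag{1.8}
$$

In these ensembles K41 therefore fails at all sufficiently high orders. So do the $\sqrt n$ law of [2] and every linear law with positive slope.

The strategy is to follow a rare event that creates a singular structure, as in the instanton approach to intermittency [9]. Our structure is a thin shear layer. It has long been known that $z$-independent Euler flows produce such layers exponentially fast [10], but those flows have probability zero in our ensembles.

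The difficulty is stability. A layer of thickness $R$ can have Kelvin–Helmholtz growth rates of order $1/R$. The standard estimate accordingly tolerates only initial perturbations of size $e^{-C/R}$, and so small a probability says nothing about exponents. We prove that large-scale perturbations of size $R^K$ are tolerated, with $K$ fixed.

The closest earlier work is the analytic theory of vortex sheets [11] and of thin vortex layers [12], including the three-dimensional theorem of Enciso, Fernández and Meyer [13]. There the layer is thin from the outset, and it is followed for a time independent of its thickness. Here it forms from band-limited data, and we need a threshold that is polynomial in its final thickness. Simulations of the Euler equations do show such layers forming without rolling up [14].

Section 2 describes the reference flow and states the stability result. Section 3 derives exact equations for the displacement between a perturbed flow and the reference flow. Section 4 estimates their solutions and proves stability. Theorems 1 and 2 are proved in Sections 5 and 6, and Section 7 discusses their scope. The Appendix contains the standard comparison of viscous and inviscid solutions.

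Unless stated otherwise, constants $c$ and $C$ depend only on $N$.

## 2. The Reference Flow

### A. Definition and derivative bounds

Write ${\bf r}=(x,y,z)$. The cellular flow

$$
V=(\sin x\cos y,\ -\cos x\sin y,\ 0) \tag{2.1}
$$

satisfies $V\cdot\nabla V=-\nabla p_0$, with $p_0=(\cos2x+\cos2y)/4$. Let $w(x,y,t)$ solve

$$
\partial_tw+V\cdot\nabla w=0,\qquad w(x,y,0)=\sin y .
$$

Then $U=V+w\,{\bf e}_z$ is an exact Euler solution with pressure $p_0$. Its initial value $u_*=U(0)$ belongs to $E_N$, and $\|u_*\|=1$.

The nonzero singular values of $\nabla V$ are $|\cos(x\pm y)|\le1$. Differentiating the equation for $w$ a total of $j$ times gives, along a trajectory,

$$
\frac{d}{dt}|\nabla^jw|\le j|\nabla^jw|+C\sum_{1\le i<j}|\nabla^iw| .
$$

By induction,

$$
|w|\le1,\qquad|\nabla w|\le e^t,\qquad|\nabla^jw|\le Ce^{jt}\quad(j\le4). \tag{2.2}
$$

### B. The shear layer

On the line $x=0$ the motion is $\dot y=-\sin y$, so $\tan(y/2)$ decays like $e^{-t}$. Hence, for $|y|<\pi$,

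$$
w(0,y,t)=\frac{2q}{1+q^2},\qquad q=e^t\tan(y/2). \tag{2.3}
$$

By (1.4), $e^{T_R+1}\le8/R$.

**Lemma 1.** *For $R\le1/100$ there is a set $G_R$ of pairs $({\bf r},{\bf e})$, of normalized measure at least $c_1R^2$, on which $\delta_RU(\tau)\ge0.35$ for all $\tau\in[T_R,T_R+1]$.*

*Proof.* Take ${\bf r}=(0,0,z)$ and ${\bf e}_0=(0,1,1)/\sqrt2$. Then $U({\bf r})=0$, and (2.3) gives

$$
\delta_RU=\frac1{\sqrt2}\left[\frac1{\cosh(\tau-T_R)}-\sin\frac R{\sqrt2}\right]\ge0.458-\frac R2 .
$$

We have $|\nabla U|\le9/R$ and $|U|\le\sqrt2$. Moving $(x,y)$ by at most $R/300$, and ${\bf e}$ by at most $1/300$, therefore changes $\delta_RU$ by at most $0.1$. These pairs, with $z$ arbitrary, form $G_R$. ∎

### C. Statement of the stability result

**Proposition.** *There are $K$ and $T_0$, depending only on $N$, with the following property. If $T\ge T_0$, $v_0\in E_N$ and $\|v_0-u_*\|\le e^{-KT}$, then the Euler solution $v$ with initial value $v_0$ is smooth on $[0,T]$, and there*

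$$
\|v(t)-U(t)\|_\infty\le e^{-T},\qquad\|\nabla v(t)\|_\infty\le Ce^t. \tag{2.4}
$$

The heuristic reason is the following. A disturbance of vertical wave number $k$ grows at a rate of order $|k|$, however thin the layer is. For parallel flows this is a consequence of Howard's semicircle theorem [15]. A large-scale perturbation of size $\delta$ excites wave number $k$ only with amplitude $\delta^{|k|/N}$. All the harmonics should thus stay small while $\delta e^{CNt}\ll1$. The next two sections give the proof.

## 3. Derivation of the Displacement Equations

The equation for $v-U$ contains the large coefficient $\nabla w$. We work instead with the displacement of fluid particles, as in [16]. Its linearized equation involves the Hessian of the pressure $p_0$, which does not depend on $w$.

### A. The relative displacement

The solution $v$ is smooth for a short time, and it continues smoothly as long as $\|\nabla v\|_\infty$ stays bounded [17]. We work on its interval of existence within $[0,T]$.

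Let $X_t$ and $\tilde X_t$ be the flow maps of $U$ and $v$. Define

$$
Y=\tilde X_t\circ X_t^{-1}={\bf r}+\eta,\qquad D=\partial_t+U\cdot\nabla,\qquad\xi=D\eta ,
$$

and the matrices

$$
J_{ij}=\partial_j\eta_i,\qquad A_{ij}=\partial_jU_i,\qquad H_{ij}=\partial_i\partial_jp_0 .
$$

The fields $\eta$ and $\xi$ are smooth and periodic, with $\eta(0)=0$ and $\xi(0)=v_0-u_*$. If $p$ is the pressure of $v$, the Euler equations read

$$
U+\xi=v\circ Y,\qquad D(U+\xi)=-(\nabla p)\circ Y,\qquad\det(I+J)=1. \tag{3.1}
$$

We shall use the commutation rules

$$
DJ=\nabla\xi-JA,\qquad D\nabla\phi=\nabla D\phi-A^{\sf T}\nabla\phi . \tag{3.2}
$$

Let $Q=\nabla\Delta^{-1}\nabla\cdot$ and $P=I-Q$ be the longitudinal and transverse projectors. The sign $\simeq$ means equality up to the gradient of a periodic function.

### B. The momentum equation

Multiply the second equation of (3.1) by $(I+J)^{\sf T}$. The right side becomes $-\nabla(p\circ Y)$. Since $DU=-\nabla p_0$ and $J^{\sf T}\nabla p_0\simeq-H\eta$, we obtain

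$$
(I+J^{\sf T})D\xi+H\eta\simeq0 .
$$

By (3.2), and because $(\nabla\xi)^{\sf T}\xi$ is a gradient,

$$
D(\xi+J^{\sf T}\xi)\simeq-H\eta-A^{\sf T}J^{\sf T}\xi . \tag{3.3}
$$

Introduce the two solenoidal fields

$$
\theta=P\eta,\qquad\pi=P(\xi+J^{\sf T}\xi),
$$

and write $\xi+J^{\sf T}\xi=\pi+\nabla\phi$. Apply the second rule in (3.2) to $Q\eta$ and to $\nabla\phi$. Using $\nabla\phi-J^{\sf T}\xi=\xi-\pi$, we find

$$
D\theta\simeq\pi-J^{\sf T}\xi+A^{\sf T}Q\eta,\qquad D\pi\simeq-H\eta+A^{\sf T}(\xi-\pi). \tag{3.4}
$$

### C. The volume constraint

Let $h(J)=\det(I+J)-1-{\rm tr}\,J$. This polynomial has only quadratic and cubic terms. The last equation of (3.1) says that $\nabla\cdot\eta=-h(J)$.

Apply $D$ to this identity, using (3.2) and ${\rm tr}(JA)=\nabla\cdot(A\eta)$. The result is $\nabla\cdot\xi=\nabla\cdot(A\eta)-Dh(J)$. Therefore

$$
\eta=\theta+Q\eta,\qquad Q\eta=-\nabla\Delta^{-1}h(J), \tag{3.5}
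$$

$$
\xi=\pi+Q(A\theta)+{\cal R},\qquad{\cal R}=Q(AQ\eta)-\nabla\Delta^{-1}Dh(J)-P(J^{\sf T}\xi). \tag{3.6}
$$

Substituting these into (3.4) and applying $P$ gives the exact system

$$
\begin{aligned}
\partial_t\theta+P(U\cdot\nabla\theta)&=\pi+F_1,\\
\partial_t\pi+P(U\cdot\nabla\pi)&=-PH\theta+PA^{\sf T}Q(A\theta)+F_2,
\end{aligned} \tag{3.7}
$$

where

$$
F_1=-P(J^{\sf T}\xi)+P(A^{\sf T}Q\eta),\qquad F_2=-PHQ\eta+PA^{\sf T}{\cal R}. \tag{3.8}
$$

The terms $Q\eta$, ${\cal R}$, $F_1$ and $F_2$ are at least quadratic in $(\eta,\xi)$.

## 4. Stability of the Thinning Layer

### A. Cancellation of the large gradient

The matrix $A$ in (3.7) contains $\nabla w$, but the projectors remove this derivative.

For solenoidal $\theta$ we have $\partial_z(\theta\cdot\nabla w)=\nabla\cdot(w\,\partial_z\theta)$, because $w$ does not depend on $z$. Hence

$$
Q(A\theta)=Q\big[(\nabla V)\theta+w\,\partial_z\theta\big]. \tag{4.1}
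$$

For a gradient $g=\nabla\phi$ we have $\nabla w\,\partial_z\phi\simeq-w\,\partial_zg$. Hence

$$
P(A^{\sf T}g)=P\big[(\nabla V)^{\sf T}g-w\,\partial_zg\big]. \tag{4.2}
$$

In both identities a horizontal derivative of $w$ has been exchanged for a vertical derivative of the perturbation.

### B. The growth rate at fixed vertical wave number

Let $f_k$ denote the part of a field $f$ proportional to $e^{ikz}$. The linear operators in (3.7) do not mix different $k$. Put

$$
\Lambda=e^T,\qquad\kappa_k=\min(1+|k|,\Lambda),\qquad\|f\|_\Lambda^2=\sum_{|\beta|\le3}\Lambda^{-2|\beta|}\|\partial^\beta f\|^2 .
$$

We denote by $\|\cdot\|_{H^s}$ the analogous sum over $|\beta|\le s$ without the powers of $\Lambda$. Thus $\|f\|_\Lambda\le\|f\|_{H^3}\le\Lambda^3\|f\|_\Lambda$.

In the norm $\|\cdot\|_\Lambda$ the projectors have norm at most one. By (2.2) and the Leibniz rule, multiplication by $w$, $\nabla V$ or $H$ has norm at most $C$, and multiplication by $A$ has norm at most $C\Lambda$. These constants do not depend on $T$.

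Taking the better of this direct bound and the one given by (4.1) and (4.2), we obtain

$$
\|Q(A\theta_k)\|_\Lambda\le C\kappa_k\|\theta_k\|_\Lambda,\qquad\|PA^{\sf T}Q(A\theta_k)\|_\Lambda\le C\kappa_k^2\|\theta_k\|_\Lambda . \tag{4.3}
$$

Next consider the transport term acting on a solenoidal $f_k$. The operator $U\cdot\nabla$ is skew-symmetric in $L^2$, so only the commutators $[\partial^\beta,U\cdot\nabla]$ enter the energy estimate. Those coming from $V$ are bounded by $C\|f_k\|_\Lambda$. Those coming from $w$ are sums of terms with $1\le|\beta'|\le|\beta|\le3$, each bounded by

$$
\Lambda^{-|\beta|}\big\|\partial^{\beta'}w\;\partial_z\partial^{\beta-\beta'}f_k\big\|\le C\Lambda^{-|\beta-\beta'|}\big\|\partial_z\partial^{\beta-\beta'}f_k\big\|\le C\min(|k|,\Lambda)\,\|f_k\|_\Lambda .
$$

It follows that

$$
\big|{\rm Re}\,\big(f_k,P(U\cdot\nabla f_k)\big)_\Lambda\big|\le C\kappa_k\|f_k\|_\Lambda^2 . \tag{4.4}
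$$

Define

$$
{\cal E}_k=\big(\kappa_k^2\|\theta_k\|_\Lambda^2+\|\pi_k\|_\Lambda^2\big)^{1/2}.
$$

Equations (3.7), (4.3) and (4.4) give

$$
\frac{d{\cal E}_k}{dt}\le C_0\kappa_k{\cal E}_k+\kappa_k\|F_{1,k}\|_\Lambda+\|F_{2,k}\|_\Lambda , \tag{4.5}
$$

with an absolute constant $C_0$. This is the essential estimate. The growth rate is at most $C_0(1+|k|)$, even though $\nabla U$ becomes as large as $e^T$.

### C. The nonlinear terms

Introduce the time-dependent norms

$$
|f|_s=\sum_{k\in\mathbb Z}e^{C_0(T-t)\kappa_k}\|f_k\|_{H^s},\qquad s=2,3,
$$

and the two quantities

$$
Z(t)=|\eta|_3+|\xi|_3,\qquad{\cal E}(t)=\sum_ke^{C_0(T-t)\kappa_k}{\cal E}_k .
$$

For fixed $T$ the weights are bounded and the fields are smooth. So $Z$ and ${\cal E}$ are finite and continuous in time.

Since $\kappa_{k+l}\le\kappa_k+\kappa_l$ and $H^2(\mathbb T^3)$ is an algebra,

$$
|fg|_2\le C|f|_2|g|_2 \tag{4.6}
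$$

with $C$ independent of $T$ and $t$. By (2.2), multiplication by the $z$-independent matrix $A$ has norm at most $C\Lambda^4$ for both $|\cdot|_2$ and $|\cdot|_3$.

Assume that $Z\le1$. The operator $\nabla\Delta^{-1}$ gains one derivative, so (3.2), (3.5) and (4.6) yield

$$
|Q\eta|_3\le CZ^2,\qquad|\nabla\Delta^{-1}Dh(J)|_3\le C\Lambda^4Z^2 .
$$

The term $P(J^{\sf T}\xi)$ loses no derivative either, because $\nabla\times(J^{\sf T}\xi)=\sum_i\nabla\xi_i\times\nabla\eta_i$. Thus

$$
|P(J^{\sf T}\xi)|_3\le C\big(|J^{\sf T}\xi|_2+|\nabla\times(J^{\sf T}\xi)|_2\big)\le CZ^2 .
$$

From (3.6) and (3.8) we conclude that

$$
|{\cal R}|_3+|F_1|_3\le C\Lambda^4Z^2,\qquad|F_2|_3\le C\Lambda^8Z^2 . \tag{4.7}
$$

### D. Closing the estimate

Multiply (4.5) by $e^{C_0(T-t)\kappa_k}$, integrate in time and sum over $k$. The decrease of the weight absorbs the term $C_0\kappa_k{\cal E}_k$. With (4.7) and $\kappa_k\le\Lambda$ we get

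$$
{\cal E}(t)\le{\cal E}(0)+C\Lambda^8\int_0^tZ^2\,ds .
$$

Conversely, (3.5), (3.6), (4.3) and (4.7) give $Z\le C\Lambda^3{\cal E}+C\Lambda^4Z^2$.

At $t=0$ we have $\theta=0$ and $\pi=\xi=v_0-u_*\in E_N$. Only modes with $|k|\le N$ are present, so

$$
{\cal E}(0)\le Z(0)\le C\Lambda^{C_0(N+1)}\|v_0-u_*\| .
$$

Choose

$$
K=18+C_0(N+1). \tag{4.8}
$$

Then $Z(0)\le C\Lambda^{-18}$, and as long as $Z\le1$,

$$
Z(t)\le C\Lambda^{-15}+C\Lambda^{11}\int_0^tZ^2\,ds+C\Lambda^4Z(t)^2 .
$$

If $Z\le\Lambda^{-13}$ on $[0,t]$, the right side is at most $C(1+T)\Lambda^{-15}$. For $T\ge T_0$ with $T_0$ large, this is less than $\frac12\Lambda^{-13}$. By continuity, $Z\le\Lambda^{-13}$ on the whole interval of existence within $[0,T]$.

The Sobolev embedding now gives $\|\eta\|_{C^1}+\|\xi\|_{C^1}\le C\Lambda^{-13}$. From (3.1),

$$
(\nabla v)\circ Y=(A+\nabla\xi)(I+J)^{-1},\qquad|(v-U)\circ Y|\le|\xi|+\|A\|_\infty|\eta|\le C\Lambda^{-12}.
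$$

The first identity gives $\|\nabla v\|_\infty\le Ce^t$, so $v$ continues smoothly up to time $T$. The second gives the remaining bound in (2.4). This proves the Proposition. ∎

## 5. The Structure Functions of Decaying Flow

From now on $R$ is small and $T=T_R+1$. Define the ball

$$
B_R=\{v_0\in E_N:\ \|v_0-u_*\|\le(R/8)^K\}.
$$

Since $e^T\le8/R$, the Proposition applies to every $v_0\in B_R$. Together with Lemma 1 it gives

$$
\delta_Rv(\tau)\ge1/3\quad\text{on }G_R,\qquad T_R\le\tau\le T. \tag{5.1}
$$

### A. From Euler to Navier–Stokes solutions

We treat all $\alpha\ge0$ at once, since the result is needed again in Section 6. For $a>0$ let

$$
\tau(s)=\int_0^sae^{-\alpha s'}ds',\qquad\tilde v(s)=ae^{-\alpha s}\,v(\tau(s)).
$$

Then $\tilde v$ solves (1.1) with $\nu=0$, $f=0$ and initial value $av_0$.

**Lemma 2.** *There is $C_1$ with the following property. Let $v_0\in B_R$, and let $u$ be a solution of (1.1) with $f=0$ such that*

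$$
\|u(0)-av_0\|\le ae^{-C_1/R},\qquad\nu\le ae^{-C_1/R}. \tag{5.2}
$$

*At any time $s$ with $\tau(s)\in[T_R,T]$ and $e^{-\alpha s}\ge1/2$, the average of $|\delta_Ru(s)|^n$ over ${\bf r}$ and ${\bf e}$ is at least*

$$
\tfrac12c_1R^2\,(ae^{-\alpha s}/4)^n .
$$

*Proof.* By (2.4) and the change of variable $s\to\tau$,

$$
\int_0^s\|\nabla\tilde v\|_\infty\,ds'\le\frac CR,\qquad\int_0^s\|\nabla\tilde v\|^2\,ds'\le\frac{Ca}{R^2}.
$$

Inequality (A.1) of the Appendix therefore gives

$$
\|u(s)-\tilde v(s)\|^2\le e^{C/R}\big(\|u(0)-av_0\|^2+\nu a\big).
$$

Put $a'=ae^{-\alpha s}\ge a/2$. For $C_1$ large, (5.2) makes the right side at most $c_1a'^2R^2/1152$.

The mean square of $\delta_R(u-\tilde v)$ is at most $4\|u-\tilde v\|^2$. By Chebyshev's inequality, $|\delta_R(u-\tilde v)|$ exceeds $a'/12$ only on a set of measure at most $c_1R^2/2$. On the rest of $G_R$, (5.1) gives $\delta_Ru\ge a'/3-a'/12=a'/4$. ∎

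### B. Proof of Theorem 1

The set $aB_R$ lies in the ball $\|u\|\le2a$ and has volume $c\,a^dR^{Kd}$. Therefore

$$
{\rm Prob}\,(u(0)\in aB_R)\ge c\,\varrho(2a)\,a^dR^{Kd}. \tag{5.3}
$$

Take $\alpha=0$ and $a=T_R/t$, so that $\tau(t)=T_R$. On the event in (5.3), apply Lemma 2 with $v_0=u(0)/a$. All other realizations contribute nonnegative amounts to $S_n^\nu$. This proves (1.5), with

$$
\zeta_*=2+Kd . \tag{5.4}
$$

In case (i), $\varrho(2a)\ge c'(R/3)^{2b/t}$, and $a\ge1$ for small $R$. Taking $\nu\to0$ and then $R\to0$ gives (1.6).

In case (ii), restrict the time average to $2T_R/s_0\le t\le4T_R/s_0$. On this interval

$$
s_0/4\le a\le s_0/2,\qquad\varrho(2a)\ge\varrho(s_0),\qquad e^{-\gamma t}\ge(R/3)^{4\gamma/s_0}.
$$

For all sufficiently small $\nu$, the average is thus at least a positive constant, independent of $R$ and $n$, times $(s_0/16)^nR^{\zeta_*+4\gamma/s_0}$. This gives (1.7). ∎

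## 6. The Structure Functions under Stationary Forcing

Between kicks $u$ is a solution of (1.1) with $f=0$, and at a kick $u(t_j^+)=u(t_j^-)+g_j$. We show that Lemma 2 applies after a fraction of the kicks that is at least a power of $R$. In this section constants may also depend on $\alpha$ and on the law of the forcing, but not on $R$, $n$ or $\nu$.

### A. The residual flow before a kick

Extend the sequence $(\sigma_j,g_j)$ to all integers $j$ by independent copies, and put

$$
W_j=\sum_{i\le j}e^{-\alpha(t_j-t_i)}\|g_i\| .
$$

This is a stationary sequence with finite mean $\langle\|g_1\|\rangle/(1-\langle e^{-\alpha\sigma_1}\rangle)$. Fix $M$ such that ${\rm Prob}(W_j\le M)\ge1/2$.

By the energy inequality, $\|u\|$ decays between kicks at least as fast as $e^{-\alpha t}$. Hence, for every $\nu$,

$$
\|u(t_j^-)\|\le e^{-\alpha\sigma_j}\big(W_{j-1}+e^{-\alpha t_{j-1}}\|u(0)\|\big). \tag{6.1}
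$$

Choose $C_2\ge1$ such that $(M+1)e^{-\alpha C_2/R}\le2\alpha e^{-C_1/R}$ for all $R\le1$.

### B. The frequency of layer-forming kicks

Set $a=2\alpha T$, so that $a\ge2\alpha$, and let $s_*=\alpha^{-1}\ln2$. Call the index $j$ *good* if

$$
W_{j-1}\le M,\qquad\sigma_j\ge C_2/R,\qquad g_j\in aB_R,\qquad\sigma_{j+1}\ge s_* .
$$

These four events are independent and involve only the forcing. We have $\varrho(2a)\ge c'(R/8)^{4b\alpha}$. The tail assumption and the volume estimate behind (5.3) then give

$$
{\rm Prob}(j\text{ is good})\ge c\,a^dR^{\,m+Kd+4b\alpha}. \tag{6.2}
$$

By the ergodic theorem, the good indices almost surely have asymptotic frequency equal to this probability. Also $t_j/j\to\langle\sigma_1\rangle$.

### C. Proof of Theorem 2

Let $\nu\le2\alpha e^{-C_1/R}$. For all sufficiently large good $j$, (6.1) gives $\|u(t_j^-)\|\le ae^{-C_1/R}$. So (5.2) holds for the flow starting at $t_j^+$, with $v_0=g_j/a$.

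No further kick occurs for $0<s<s_*$. On this interval $e^{-\alpha s}\ge1/2$, and $\tau(s)=2T(1-e^{-\alpha s})$ increases from $0$ to $T$ at speed at most $a$. It therefore spends a time of at least $1/a$ in $[T_R,T]$.

By Lemma 2, each such kick contributes at least $c\,a^{-1}R^2(a/8)^n$ to the time integral of the average of $|\delta_Ru|^n$ over ${\bf r}$ and ${\bf e}$. Combining this with (6.2) and $a\ge2\alpha$, we find that almost surely the lower limit of the long-time average is at least

$$
c\,(\alpha/4)^n\,R^{\,\zeta_*+m+4b\alpha}. \tag{6.3}
$$

By Fatou's lemma the same bound holds after the ensemble average. It is uniform as $\nu\to0$, so (1.8) follows. ∎

## 7. Concluding Remarks and Open Questions

The argument of [2] reached anomalous scaling through an assumption about the dissipation, and reached a formula for $\zeta_n$ through a closure. For the ensembles considered here neither step is needed to exclude K41. Velocity jumps of finite size occur across a distance $R$ with probability at least a fixed power of $R$, and this bounds all the exponents at once. If the exponents are positive at any order, they cannot be proportional to $n$.

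The proof requires no information about typical realizations. In particular it does not assume smoothness, uniqueness or a dissipative anomaly. It uses the full nonlinearity of the equations, and the pressure is essential to the cancellations (4.1) and (4.2).

The results have definite limits.

1. **Low orders are not reached.** The constant $\zeta_*$ is large and depends on $N$. We obtain nothing useful about $\zeta_4$ or $\zeta_6$, and the relation $\mu=2\zeta_2-\zeta_4$ is neither proved nor disproved.

2. **The events used are rare and laminar.** They are flows that stay close to a $z$-independent state long enough to form a sheet. The conclusion is thus related to Landau's objection to universality [18], with exponents in place of prefactors. We do not show that these events dominate the moments, or that they explain the saturation of transverse exponents reported in simulations [19].

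3. **Some natural ensembles remain open.** For Gaussian data at one fixed time, (1.5) carries a factor $\exp[-C(\ln R)^2/t^2]$, which is too small to bound the exponents. In the stationary problem we need waiting times of order $1/R$ to remove the small scales left by earlier kicks. Poisson and white-noise forcing are therefore not covered.

4. **The viscosity must be very small.** The condition on $\nu$ in (5.2) is harmless for the exponents (1.3), but it gives no estimate at laboratory Reynolds numbers.

A viscous version of Section 4, valid when $\nu$ is a power of $R$, would address the last point. The harder problem is to follow a thinning layer inside a flow that is already turbulent.

## Appendix: Comparison of Viscous and Inviscid Solutions

Let $u$ be a solution of (1.1) with $f=0$. Let $\tilde v$ be a smooth solution with the same $\alpha$ and with $\nu=0$. Testing the equation for $u$ with $\tilde v$ gives

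$$
(u,\tilde v)\Big|_0^s=\int_0^s\Big[\big(u,(u-\tilde v)\cdot\nabla\tilde v\big)-\nu(\nabla u,\nabla\tilde v)-2\alpha(u,\tilde v)\Big]ds' .
$$

Subtract this from the sum of the energy inequality for $u$ and the energy identity for $\tilde v$. Put $\psi=u-\tilde v$, and use $(\tilde v,\psi\cdot\nabla\tilde v)=0$. Then

$$
\tfrac12\|\psi(s)\|^2\le\tfrac12\|\psi(0)\|^2+\int_0^s\Big[-(\psi,\psi\cdot\nabla\tilde v)-\nu\|\nabla u\|^2+\nu(\nabla u,\nabla\tilde v)-\alpha\|\psi\|^2\Big]ds' .
$$

The two viscous terms sum to at most $\nu\|\nabla\tilde v\|^2/4$. Gronwall's inequality yields

$$
\|\psi(s)\|^2\le\Big(\|\psi(0)\|^2+\frac\nu2\int_0^s\|\nabla\tilde v\|^2ds'\Big)\exp\Big(2\int_0^s\|\nabla\tilde v\|_\infty\,ds'\Big). \tag{A.1}
$$
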